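# Arithmetic quantum unique ergodicity for hyperbolic manifolds of every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Hecke–Maass forms of large eigenvalue equidistribute on every finite-volume congruence hyperbolic $n$-manifold with $n\ge4$. This was previously known only for $n=2,3$. The main new tool is a commutator estimate on the graph of Kneser neighbours. It excludes concentration along large subgroups that are out of reach of the usual amplification method. A variant of the estimate excludes escape of mass, with a uniform exponential bound.

## 1. Introduction

Rudnick and Sarnak [RS] conjectured that high-energy Laplace eigenfunctions on a negatively curved manifold equidistribute. The arithmetic form of the conjecture (AQUE) concerns Hecke eigenfunctions on congruence quotients.

Silberman and Venkatesh [SV2] proved AQUE for non-degenerate sequences on quotients attached to division algebras of prime degree. They also identified a main obstacle to going further. In general, Hecke translates of a small set return to it along large rational subgroups. Even locally, on a building, it is hard to show that an eigenfunction cannot concentrate on an orbit of such a subgroup. We overcome this obstacle for real hyperbolic manifolds.

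### 1.1. Results

Let $n\ge4$, $N=n+1$ and $G_1=\mathrm{SO}(n,1)^\circ$. Fix $o\in\mathbb H^n$. Let $\mathbf G$ be a connected $\mathbb Q$-simple adjoint group with $\mathbf G(\mathbb R)^\circ=G_1\times G_c$, where $G_c$ is compact. For a compact open subgroup $K_f\subset\mathbf G(\mathbb A_f)$ put
$$\Lambda=\mathbf G(\mathbb Q)\cap\mathbf G(\mathbb R)^\circ,\qquad \Gamma=\Lambda\cap K_f,\qquad X=\Gamma\backslash G_1,\qquad Y=\Gamma\backslash\mathbb H^n.$$
Every congruence hyperbolic $n$-orbifold is finitely covered by such a $Y$. We give $X$ and $Y$ their invariant probability measures.

Let $L$ be a number field. Let $\mathcal P$ consist of all but finitely many of the primes that split completely in $L$. By strong approximation and class field theory, $\Lambda K_f$ is a group, and we may choose $L$ and $\mathcal P$ so that it contains $\mathbf G(\mathbb Q_p)$ for all $p\in\mathcal P$. The spherical Hecke algebras at these primes then act on functions on
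$$X=\Lambda\backslash(G_1\times\Lambda K_f/K_f)$$
and on $Y$. A *Hecke–Maass form* is a joint $L^2$-eigenfunction of these algebras and the Laplacian. Enlarging $L$, or removing finitely many primes, only weakens this requirement.

**Theorem A.** *Let $\psi_j$ be Hecke–Maass forms on $Y$ of norm one, with Laplace eigenvalues tending to infinity. Then for every bounded continuous $f$,*
$$\int_Y f\,|\psi_j|^2\longrightarrow\int_Y f.$$
*Their microlocal lifts converge to Haar measure on $X$.*

**Theorem B.** *Every Hecke–Maass cusp form $\psi$ on $Y$ of norm one satisfies*
$$\int_{\operatorname{dist}(y,o)>t}|\psi(y)|^2\,dy\ll e^{-t/5}\qquad(t\ge0),$$
*with a constant independent of $\psi$.*

### 1.2. Previous results

For $n=2$, AQUE is due to Lindenstrauss [L1], using [BL]. Soundararajan [So] completed the non-compact case. For $n=3$ it is due to Shem-Tov and Silberman [SS1], who use Zaman's non-escape theorem.

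For $n=4$ there were three partial results.

- Shem-Tov and Silberman [SS2] showed, for a particular lattice, that scarring can occur only on totally geodesic hypersurfaces.
- De Faveri and Shem-Tov [dFS1] excluded escape of mass.
- The same authors [dFS2] proved equidistribution for the thin family of Pitale lifts. They mention work in progress with Marshall on general forms in dimension four.

The case of large $n$ is described in [SS2] as apparently completely open. To my knowledge, Theorem A is new for every $n\ge4$, and non-escape of mass is new for every $n\ge5$.

### 1.3. Method

The neighbour operator $T$ on self-dual $p$-adic lattices has degree $d\asymp p^{N-2}$. An algebraic totally geodesic subspace gives an involution $\theta$. The part of $T$ that stays among $\theta$-stable lattices can have norm $p^{N-3}$, which is much larger than $\sqrt d$. This defeats the usual amplification method (see [dFS2, §1]).

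We construct an operator $D$, not a Hecke operator, for which this large part cancels in $[T,D]$. What remains has norm $O(d)$ and is positive on the stable lattices. Since $\langle[T,D]F,F\rangle=0$ for an eigenfunction $F$, a definite share of the mass of $F$ lies off those lattices. The idea is borrowed from the virial and Mourre estimates of scattering theory.

The overall strategy is that of Lindenstrauss, with the measure classification of [EL]. The induction on dimension in §4 is a quantitative version of an idea in [SS1]. The Diophantine arguments descend from [BL, SV2], and §3 is inspired by [So].

### 1.4. Conventions

Let $\mathrm{PGO}^+$ be the adjoint group of the standard form of signature $(n,1)$. It acts on the matrix algebra $M_N$ by conjugation. In suitable coordinates, the projection $\rho:\mathbf G\to\mathrm{PGO}^+$ onto the non-compact factor is defined over a number field. We take $L\subset\mathbb C$ Galois over $\mathbb Q$, containing this field and $\sqrt{-1}$.

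Each Galois conjugate $\rho^\tau$ is a projection onto a simple factor. If it has the same kernel as $\rho$, then $\rho^\tau=\alpha_\tau\circ\rho$ for an automorphism $\alpha_\tau$. This automorphism is conjugation by some $h_\tau\in\mathrm O_N(\overline{\mathbb Q})$, with one exception. For $N=8$, some $\alpha_\tau$ may carry the standard representation to a half-spin representation. We call this the *triality case*.

Enlarge $L$ and shrink $\mathcal P$ so that all these data are defined over $L$ and integral at $\mathcal P$, and so that every $p\in\mathcal P$ is large. Then $\mathbf G(\mathbb Q_p)$ is a product of copies of the split group $\mathrm{PGO}^+(\mathbb Q_p)$. Moreover $K_f=K_pK^p$, where $K_p$ is the product of the groups $\mathrm{PGO}^+(\mathbb Z_p)$.

Implied constants in §2 depend only on $N$. Later they may depend on the data just fixed. The letter $C$ denotes a constant that may change from line to line.

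## 2. The neighbour graph

### 2.1. Preliminaries

Let $p$ be large. Let $V$ be a split quadratic space over $\mathbb Q_p$ of dimension $N\ge5$ containing a self-dual lattice, and let $\mathcal L$ be the set of its self-dual lattices.

Two lattices are *neighbours* if their intersection has index $p$ in both. The neighbours of $x$ correspond bijectively to the isotropic lines $\ell\subset\bar x=x/px$, by
$$x_\ell=\{v\in x:(v,u)\in p\mathbb Z_p\}+\mathbb Z_p\,p^{-1}u.$$
Here $u\in x$ is any isotropic lift of a generator of $\ell$. If $u'\in x$ is isotropic with $(u,u')=1$, then
$$x=\langle u,u'\rangle\perp x',\qquad x_\ell=\langle p^{-1}u,pu'\rangle\perp x'.$$

Let $T$ be the adjacency operator and $d\asymp p^{N-2}$ the degree. The set $\mathrm{PGO}^+(\mathbb Q_p)/\mathrm{PGO}^+(\mathbb Z_p)$ is a union of such graphs, for scalar multiples of the form. Everything below applies to it, and there $T$ is a self-adjoint Hecke operator.

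**Lemma 2.1.** *Let $f:\mathcal L\to\mathbb C$ satisfy $Tf=\lambda f$ with $\lambda\in[-d,d]$.*

(a) *We have $|f(x)|^2\ll\sum_{1\le\operatorname{dist}(x,y)\le2}|f(y)|^2$.*

(b) *For each $K$ there is $k$, independent of $f$ and $\lambda$, such that $K|f(x)|^2\le\sum_{\operatorname{dist}(x,y)\le k}|f(y)|^2$.*

*Proof.* By [Mac], the spectral measure of $T$ at $\delta_x\in\ell^2(\mathcal L)$ is the image of an absolutely continuous measure on a compact torus under $p^{(N-2)/2}\sum_i(t_i+t_i^{-1})$. So it has no atoms, and $\|T^2\delta_x\|\ll d$.

For (a), apply Cauchy–Schwarz to $\lambda f(x)=Tf(x)$ if $\lambda^2\ge d/2$. Otherwise apply it to $(\lambda^2-d)f(x)=\sum_{y\ne x}T^2(x,y)f(y)$.

For (b), choose a polynomial $q$ with $|q(\lambda)|>1$ and $\|q(T)\delta_x\|^2<1/K$, and apply Cauchy–Schwarz. By compactness, finitely many polynomials serve all $\lambda$. ∎

We shall use $T$ on $L^2$-spaces of the following kind. A unimodular group acts properly on a product $\Xi\times\mathcal L$, preserving a measure and fixing the auxiliary datum $\theta$ or $e$ introduced below. The space $\Xi$ may be a point. Functions are equivariant, with values in a unitary representation, and norms are computed on the quotient.

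The only property we need is mass transport: for invariant $k\ge0$,
$$\int\sum_yk(x,y)\,dx=\int\sum_xk(x,y)\,dy.$$
It gives the *Schur test*. If an operator sums over an invariant family of paths, with at most $a$ starting and at most $b$ ending at each vertex, then its norm is at most $\sqrt{ab}$.

We also use two facts over $\mathbb F_p$. First, in a non-degenerate space of dimension $k\ge1$, the equation $(v,v)=c$ has at most $2p^{k-1}$ solutions. Second, let $W$ have dimension $k$, and let $c_v$ be Hilbert space vectors indexed by the lines $v\subset W$. Then
$$\sum_{u\in W^*}\Big\|\sum_v\big(p\,1_{u(v)=0}-1\big)c_v\Big\|^2=p^k(p-1)\sum_v\|c_v\|^2.\tag{2.1}$$
This is Plancherel's formula, because $p\,1_{u(v)=0}-1=\sum_{0\ne w\in v}e^{2\pi i u(w)/p}$.

**Lemma 2.2.** *Let $\ell,\ell'\subset\bar x$ be non-orthogonal isotropic lines. Put $y=x_\ell$ and write $x=y_{m_0}$. The isotropic lines $m\subset m_0^\perp$ with $m\neq m_0$ map $p$-to-one onto the isotropic lines $v$ of*
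$$m_0^\perp/m_0=(x\cap y)/(px+py)=\ell^\perp/\ell\cong(\ell+\ell')^\perp.$$
*For each such $m$ there is an isotropic lift $u$ of $\ell$ such that, for every isotropic lift $u'$ of $\ell'$ with $(u,u')=1$,*
$$\begin{aligned}x&=\langle u,u'\rangle\perp x',&y&=\langle p^{-1}u,pu'\rangle\perp x',\\ x_v&=\langle u,u'\rangle\perp x'_v,&y_m&=\langle p^{-1}u,pu'\rangle\perp x'_v.\end{aligned}\tag{2.2}$$

*Proof.* Start with any hyperbolic pair $u_0,u_0'$ lifting $\ell,\ell'$, with orthogonal complement $x_0'$. Then $m_0$ is spanned by $pu_0'$. The line $m$ is spanned by $\beta pu_0'+\tilde v$, where $\tilde v\in x'_0$ lifts $v$ and $\beta$ is arbitrary modulo $p$. This proves the first claim.

Choose $w\in x_0'$ with $(w,\tilde v)\equiv-\beta$, and put $u=u_0+pw-\frac12p^2(w,w)u_0'$. Then $u$ is isotropic, and $p^{-1}u$ is orthogonal to $m$ in $\bar y$. For any $u'$ as stated, $pu'$ spans $m_0$, so it too is orthogonal to $m$. Hence $m\subset\bar x'$, which gives (2.2). ∎

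### 2.2. The commutator estimate

Let $\theta\ne\pm1$ be an orthogonal involution of $V$. Call $x$ *stable* if $\theta x=x$. Let $E$ be multiplication by the indicator function of the stable lattices.

**Proposition 2.3.** *We have $\|[T,E]\|\ll\sqrt d$. There is an operator $D=(1-E)DE$, supported on edges, such that*
$$\|D\|\le\sqrt d,\qquad E[T,D]E\ge\tfrac d2E,\qquad\|[T,D]\|\ll d.$$

*Proof.* **Step 1: paths of length one.** A stable lattice splits into eigenlattices $x=x_1\perp x_2$, of ranks $N_1,N_2\ge1$. Call an isotropic line $\ell\subset\bar x$

- *pure* if it lies in $\bar x_1$ or $\bar x_2$;
- *generic* if it is not orthogonal to $\theta\ell$;
- *singular* otherwise.

Both components of a non-generic line are isotropic. So there are $O(p^{N-3})=O(d/p)$ non-generic lines. Since $\theta x_\ell=x_{\theta\ell}$, the neighbour $x_\ell$ is stable exactly when $\ell$ is pure.

For any $y\in\mathcal L$ put $y^+=y+\theta y$, and let $r(y)$ be the minimal number of generators of $y^+/y$. A neighbour $w$ of $y$ is determined by the group $(w+y)/y$, which has order $p$. Hence
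$$y\text{ has at most }2p^{r(y)-1}\text{ neighbours contained in }y^+.\tag{2.3}$$

Let $y=x_\ell$, with $x$ stable and $\ell$ not pure. The hyperplanes $\ell^\perp$ and $\theta\ell^\perp$ span $\bar x$, so
$$y^+=x+\mathbb Z_pp^{-1}u+\mathbb Z_pp^{-1}\theta u,\qquad[y^+:y]=p^2.\tag{2.4}$$
Thus $x\subset y^+$ and $r(y)\le2$.

If $\ell$ is generic, then $(p^{-1}u,p^{-1}\theta u)$ has valuation $-2$. So $y^+/y$ is cyclic, and $x$ is the only stable neighbour of $y$. We then call $y$ a *child* of $x$. Define $DF(y)=F(x)$ if $y$ is a child of $x$, and $DF(y)=0$ if $y$ is not a child.

Then $\|D\|\le\sqrt d$, and $E[T,D]E=ETD=D^*D\ge\frac d2E$. The operator $(1-E)TE-D$ sums over singular edges. Of these, $O(d/p)$ start and $O(p)$ end at any vertex. By the Schur test $\|(1-E)TE\|\ll\sqrt d$, and so $\|[T,E]\|\ll\sqrt d$.

Put $B=ETE$. Since $DT=DB+DET(1-E)$, it remains to prove
$$\|TD-DB\|\ll d.\tag{2.5}$$

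**Step 2: paths of length two.** The operator $TD$ sums over paths $x\to y\to z$, where $y=x_\ell$ is a child of $x$ and $z=y_m$. Use Lemma 2.2 with $\ell'=\theta\ell$ and $u'=\theta u/(u,\theta u)$. The two summands of $V$ underlying (2.2) are then $\theta$-invariant. There are five kinds of path.

| Kind | Condition | Paths starting at $x$ |
|---|---|---|
| 0 | $m=m_0$ | $O(d)$ |
| 1 | $m\not\perp m_0$ | $O(d^2)$ |
| 2 | $v$ generic | $O(d^2/p)$ |
| 3 | $v$ singular | $O(d^2/p^2)$ |
| 4 | $v$ pure | see Step 3 |

In kinds 2–4 we have $m\perp m_0$ and $m\ne m_0$. The counts follow because $\bar x'$ has $O(p^{N-4})$ isotropic lines, of which $O(p^{N-5})$ are singular. Kind 0 contributes $D^*D$, which has norm at most $d$.

We claim that a path of kind $i\in\{1,2,3\}$ has $r(z)\le i$ and $y\subset z^+$. Let $\tilde m\in y$ be an isotropic lift of $m$. Then
$$z^+\subset y^++\mathbb Z_pp^{-1}\tilde m+\mathbb Z_pp^{-1}\theta\tilde m.$$
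The right side contains $z$ with index at most $p^4$. So if $[z^+:z]\ge p^4$, equality holds and $y\subset z^+$.

In kind 1 we may take $\tilde m=p^{-1}w$ with $w\equiv u\pmod{px}$. Then $p^{-2}w\in z$, and $(p^{-2}w,p^{-2}\theta w)$ has valuation $-4$. Thus $z^+/z$ is cyclic of order $p^4$.

In kinds 2 and 3, (2.2) gives
$$z^+/z\cong\mathbb Z/p^2\oplus(x_v')^+/x_v'.$$
By Step 1 applied to $x'$, the second summand has order $p^2$, and it is cyclic in kind 2. This proves the claim.

Since $y$ determines $x$, (2.3) shows that $O(p^{i-1})$ paths of kind $i$ end at any vertex. By the Schur test, kinds 1–3 contribute operators of norm $O(d)$.

**Step 3: the cancellation.** Consider a path of kind 4. By (2.2), $z$ is a child of the stable lattice $x_v$, and $x_v\to z\to y$ is again of kind 4. This reversal is an involution on such paths.

It follows that the operator $K_4$ given by these paths has range supported on children. At a child $x_\ell$ of $x$,
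$$K_4F(x_\ell)=p\sum_{v\text{ pure},\ v\perp\ell}F(x_v).$$
Here we used that a pure line orthogonal to $\ell$ is also orthogonal to $\theta\ell$. Therefore
$$(K_4-DB)F(x_\ell)=\sum_{v\text{ pure}}(p\,1_{v\perp\ell}-1)F(x_v).$$

The part of this sum with $v\subset\bar x_1$ depends only on the first component $u_1$ of a generator of $\ell$. Each $u_1$ extends to at most $2p^{N_2-1}$ isotropic vectors, and each line has $p-1$ generators. Apply (2.1), and do the same for $\bar x_2$. We obtain
$$\sum_{\ell\text{ generic}}\|(K_4-DB)F(x_\ell)\|^2\ll p^{N-1}\sum_{v\text{ pure}}\|F(x_v)\|^2.$$
Now integrate over stable $x$. Each has $O(p^{N-3})$ stable neighbours, so $\|K_4-DB\|^2\ll p^{2N-4}\asymp d^2$. This proves (2.5). ∎

**Corollary 2.4.** *Let $E_0\le E$ be an invariant indicator function with $\|[T,E_0]\|\le K\sqrt d$. Let $E_1$ be the indicator function of the vertices within distance one of its support. For real $\lambda$ and $F\in L^2$,*
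$$\|E_0F\|\ll_K\|(1-E_0)F\|+d^{-1/2}\|E_1(T-\lambda)F\|.$$

*Proof.* Put $\Theta=[T,DE_0]=[T,D]E_0+D[T,E_0]$. Then $\|\Theta\|\ll_K d$. Since $E_0D=0$, we also have $E_0\Theta E_0\ge\frac d2E_0$. Hence
$$|\langle\Theta F,F\rangle|\ge\tfrac d2\|E_0F\|^2-O_K\big(d\,\|F\|\,\|(1-E_0)F\|\big).$$
On the other hand,
$$\langle\Theta F,F\rangle=\langle DE_0F,(T-\lambda)F\rangle-\langle(T-\lambda)F,E_0D^*F\rangle,$$
which has modulus at most $2\sqrt d\,\|F\|\,\|E_1(T-\lambda)F\|$. Comparing the two bounds gives the result. ∎

### 2.3. The estimate at a cusp

Fix an isotropic vector $e\ne0$. Say that $x$ has *level* $k$ if $p^ke$ is primitive in $x$.

**Proposition 2.5.** *Suppose that $TF=\lambda F$ with $\lambda$ real, and that the restriction $F_k$ of $F$ to each level is in $L^2$. Put $w(k)=\|F_k\|^2$. For every $k$, at least one of the following holds:*
$$w(k)\ll w(k+1),\qquad w(k)\ll w(k+2),\qquad w(k)^2\ll w(k-1)w(k+1).\tag{2.6}$$

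*Proof.* Let $x$ have level $k$, and let $\ell_e\subset\bar x$ be spanned by $p^ke$. The neighbour $x_\ell$ has

- level $k-1$ if $\ell=\ell_e$ (we call it the parent of $x$);
- level $k$ if $\ell\perp\ell_e$ and $\ell\neq\ell_e$;
- level $k+1$ for the remaining $p^{N-2}$ lines.

Thus $T=U+B+U^*$, where $UF$ evaluates $F$ at the parent and $B$ preserves levels.

Let $x_\ell$ have parent $x$. Apply Lemma 2.2 with $u'$ a unit multiple of $p^ke$. By (2.2), the parent of $y_m$ is $x_v$. Hence
$$[B,U]F(x_\ell)=\sum_{v\perp\ell_e,\ v\ne\ell_e}(p\,1_{v\perp\ell}-1)F(x_v),$$
where the sum is over isotropic lines. The isotropic vectors not orthogonal to $\ell_e$ inject into $\bar x/\ell_e=(\ell_e^\perp)^*$. So by (2.1), the sum of the squared norms over these $\ell$ is at most $p^{N-1}\sum_v\|F(x_v)\|^2$. There are $O(p^{N-3})$ lines $v$, and therefore $\|[B,U]\|\ll p^{N-2}$.

Divide $U$, $B$ and $\lambda$ by $p^{(N-2)/2}$. Now $U$ is an isometry, $\|[B,U]\|\ll1$, and
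$$(\lambda-B)F_k=UF_{k-1}+U^*F_{k+1}.$$
Pair the equation at level $k+1$ with $UF_k$, and use the equation at level $k$. This gives
$$\|F_k\|^2+\langle U^*F_{k+2},UF_k\rangle=\big\langle F_{k+1},\,U^2F_{k-1}+UU^*F_{k+1}-[B,U]F_k\big\rangle.$$
Hence
$$w(k)\ll\sqrt{w(k)w(k+2)}+\sqrt{w(k-1)w(k+1)}+w(k+1)+\sqrt{w(k)w(k+1)},$$
which implies (2.6). ∎

## 3. No escape of mass

Suppose $Y$ is not compact. Then $\mathbf G$ is isotropic. By Tits's classification it is the adjoint group of $\mathbf G'=\mathrm{SO}(V)$, for a rational quadratic space $V$ of signature $(n,1)$.

Fix a rational isotropic vector $e\neq0$ and put $\eta(v)=(v,e)e$. Define the height
$$h(g)=-\tfrac12\sum_v\log\|g_v^{-1}\eta g_v\|_v\qquad(g\in\mathbf G(\mathbb A)),$$
where the sum is over all places. The norms are invariant under $K_f$ and the stabilizer of $o$. They are the standard ones at almost all primes, including those in $\mathcal P$. If $p\in\mathcal P$ and $g_p\in\mathbf G'(\mathbb Q_p)$ corresponds to a lattice of level $k$, then $p$ contributes $-k\log p$ to $h(g)$.

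Let $Y_t\subset Y$ be the set where $h(\gamma g)\le t$ for all $\gamma\in\mathbf G(\mathbb Q)$. By reduction theory, for $t\geq0$,
$$Y_t\text{ lies between the images of }B(o,t-C)\text{ and }B(o,t+C).\tag{3.1}$$
The $p$-neighbours of a point of $Y_t$ lie in $Y_{t+\log p}$. For compact $Y$ we put $Y_t=Y$, and both statements remain true.

Let $\psi$ be as in Theorem B. Extend it by zero to $\mathbf G(\mathbb Q)\backslash\mathbf G(\mathbb A)$ and pull it back to $\mathbf G'(\mathbb A)$. Let $\mathbf P\subset\mathbf G'$ be the stabilizer of the line $\mathbb Qe$, and put
$$M(t)=\int_{\mathbf P(\mathbb Q)\backslash\mathbf G'(\mathbb A)}1_{h\ge t}\,|\psi|^2.$$
Reduction theory gives $M(0)\ll1$ and $\int_{Y\setminus Y_t}|\psi|^2\ll M(t)$. Since $\psi$ is bounded, $M(t)\ll_\psi e^{-(n-1)t}$ for all real $t$.

**Lemma 3.1.** *Let $\mathcal Q\subset\mathcal P$ be finite. Then $M$ is an integral, against a positive measure, of functions*
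$$m(t)=\sum_{a\in\mathbb Z^{\mathcal Q}:\ h(a)\ge t}w(a),\qquad w(a)=\prod_pw_p(a_p),\qquad h(a)=h_0-\sum_pa_p\log p,$$
*where $h_0\in\mathbb R$ and each $w_p\ge0$ satisfies (2.6).*

*Proof.* Write $\mathbf P=\mathbf N\rtimes(\mathbb G_m\times\mathrm{SO}(V_0))$, where $\mathbf N\cong V_0$ and $V_0$ is definite. A non-trivial character $\xi$ of $\mathbf N(\mathbb Q)\backslash\mathbf N(\mathbb A)$ corresponds to a non-zero vector of $V_0$. Its stabilizer in the Levi subgroup contains the anisotropic group $\mathbf H=\mathrm{SO}(\xi^\perp)$ with index two. The group $\mathbf R=\mathbf H\mathbf N$ is unimodular and fixes $e$.

Let $\psi_\xi$ be the Fourier coefficient. Cuspidality, Parseval's formula and unfolding give
$$M(t)=\sum_\xi c_\xi\int_{\mathbf R(\mathbb A)\backslash\mathbf G'(\mathbb A)}1_{h(g)\ge t}\,\|\psi_\xi(\,\cdot\,g)\|^2_{L^2(\mathbf H(\mathbb Q)\backslash\mathbf H(\mathbb A))}\,dg.$$
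Here $c_\xi>0$, and $\xi$ runs over representatives of the rational Levi orbits.

The quotient $\mathbf H(\mathbb Q)\backslash\mathbf H(\mathbb A)$ is compact. So its $L^2$-space is a Hilbert sum of irreducible representations $\sigma=\bigotimes_{p\in\mathcal Q}\sigma_p$ of $\prod_{p\in\mathcal Q}\mathbf H(\mathbb Q_p)$. Also $\psi$ is a spherical Hecke eigenvector in a unitary representation. It therefore generates an irreducible representation $\bigotimes\pi_p$ of $\prod_{p\in\mathcal Q}\mathbf G'(\mathbb Q_p)$, and $\psi=\bigotimes\psi_p$.

Fix $\xi$, a summand $\sigma$, and the components $g^{\mathcal Q}$ of $g$ outside $\mathcal Q$. The map $\phi\mapsto\mathrm{pr}_\sigma\phi_\xi(\,\cdot\,g^{\mathcal Q})$ intertwines $\bigotimes\pi_p$ with $\bigotimes(\sigma_p\otimes\xi_p)$ under $\prod\mathbf R(\mathbb Q_p)$.

Uniqueness of Bessel models ([AGRS], [W], [GGP, §15]) states that, for irreducible smooth representations,
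$$\dim\mathrm{Hom}_{\mathbf R(\mathbb Q_p)}(\pi_p,\sigma_p\otimes\xi_p)\le1.$$
So our map is a pure tensor $\bigotimes l_p$.

The function $F_p(g)=l_p(g\psi_p)$ is an $\mathbf R(\mathbb Q_p)$-equivariant eigenfunction of $T$ on $\mathcal L$. Let $w_p(k)$ be its squared norm on level $k$. Integrating over the components in $\mathcal Q$ gives the stated formula.

We may discard the terms that vanish identically. Since $M(t)<\infty$ for all $t$, all $w_p(k)$ are finite in almost every remaining term. So Proposition 2.5 applies. ∎

**Lemma 3.2.** *Suppose $\mathcal Q$ consists of $3r$ primes in $[P,2P]$, and put $t=2\log(2P)$. Then each $m$ in Lemma 3.1 satisfies*
$$m(t)\ll m(0)^{1/2}\big(m(2t-3)+m(0)/r\big)^{1/2}.$$

*Proof.* Partition $\mathcal Q$ into $r$ triples. A *move* is a vector $b=e_p+e_q\in\mathbb Z^{\mathcal Q}$, where $p,q$ lie in one triple and may be equal. Adding a move lowers $h$ by an amount in $[2\log P,t]$. Note that $4\log P\ge2t-3$.

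Fix $a$ and a triple. Either one prime of the triple satisfies the second alternative of (2.6), or two satisfy the first, or two satisfy the third. So some move $b$ in the triple satisfies
$$\text{(I)}\ \ w(a)\le Cw(a+b)\qquad\text{or}\qquad\text{(II)}\ \ w(a)^2\le Cw(a-b)w(a+b).$$
Thus $r\,m(t)\le\Sigma_{\rm I}+\Sigma_{\rm II}$, where each $\Sigma$ is the sum of $w(a)$ over pairs $(a,b)$ of that type with $h(a)\ge t$. By Cauchy–Schwarz,
$$\Sigma_{\rm II}\ll r\,m(0)^{1/2}m(2t-3)^{1/2}.$$

For type (I), put $X_b(c)=w(c-b)/w(c)$ if $w(c)>0$ and this ratio is at most $C$. Put $X_b(c)=0$ otherwise. Substituting $c=a+b$ gives
$$\Sigma_{\rm I}\le\sum_{h(c)\ge0}w(c)\sum_bX_b(c)\le m(0)^{1/2}\Big(\sum_{b,b'}\sum_{h(c)\ge0}w(c)X_b(c)X_{b'}(c)\Big)^{1/2}.$$
Pairs $b,b'$ from the same triple contribute $O(r\,m(0))$ to the double sum. For different triples, the product form of $w$ gives
$$w(c)X_b(c)X_{b'}(c)\le w(c-b-b').$$
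These pairs therefore contribute $O(r^2m(2t-3))$. ∎

*Proof of Theorem B.* By Cauchy–Schwarz, the inequality of Lemma 3.2 also holds for $M$. For large $t$, Chebotarev's theorem allows $r\gg e^{t/2}/t$. Hence
$$M(t)\ll M(2t-3)^{1/2}+e^{-t/5}.$$
The number $\Phi=\sup_{t\ge0}e^{t/5}M(t)$ is finite. The last inequality and $M(0)\ll1$ give $\Phi\ll\Phi^{1/2}+1$. So $\Phi\ll1$, and (3.1) finishes the proof. ∎

## 4. Mass near totally geodesic subspaces

Let $\psi_j$ be as in Theorem A. An $L^2$-eigenfunction with eigenvalue above $(n-1)^2/4$ is cuspidal, so we may assume that Theorem B applies to every $\psi_j$.

Let $A=\{a_t\}$ be the group of transvections along a geodesic through $o$. We use the microlocal lift of [SV1], restated in [SV2, Theorem 6.2]. Its non-degeneracy hypothesis is automatic in rank one. After passing to a subsequence, it gives Hecke eigenfunctions $\phi_j$ on $X$ of norm one such that:

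- $|\phi_j|^2dx$ converges to an $A$-invariant measure $\nu$;
- $|\psi_j|^2dy$ converges to the projection $\mu$ of $\nu$.

By Theorem B these are probability measures. We use the same letters for their lifts to $G_1$ and $\mathbb H^n$. For a bounded Borel set $\mathcal U\subset\mathbb H^n$ put
$$\bar\mu(\mathcal U)=\limsup_j\int_{\mathcal U}|\psi_j|^2.$$

### 4.1. Special subspaces

Let $R\ge2$. An algebraic matrix has *size at most $R$* if some positive integer $\le R$ clears its denominators and all conjugates of its entries have modulus $\le R$. In this section, constants may also depend on a bound $m$ for the degrees of the fields involved.

A non-zero number of size $\le R$ has an inverse of size $\le R^C$. So a matrix $b$ of size $\le R$ has the following properties.

**(L1)** $\operatorname{dist}(v,\ker b)\le R^C|bv|$ for all $v$. This follows from Cramer's rule.

**(L2)** If $b$ is diagonalizable, the spectral projection onto $\ker b$ is a polynomial in $b$ of bounded degree, with coefficients of size $\le R^C$. Indeed, if the characteristic polynomial is $t^k\chi(t)$ with $\chi(0)\ne0$, the projection is $\chi(b)/\chi(0)$.

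Let $S\subsetneq\mathbb H^n$ be a non-empty totally geodesic subspace, in the hyperboloid model. Let $\theta_S$ be the involution equal to $+1$ on the span of $S$ and $-1$ on its orthogonal complement.

If $L'\supset L$ is Galois over $\mathbb Q$, then $M_N(L')$ is a $\mathbb Q$-rational representation of $\mathbf G$. For $g\in\mathbf G(\mathbb R)$, the vector $g^{-1}\cdot\theta$ has components $\rho^\tau(g)^{-1}\theta^\tau\rho^\tau(g)$, where $\tau\in\mathrm{Gal}(L'/\mathbb Q)$. Write $|g^{-1}\cdot\theta|$ for the largest modulus of their entries.

**Definition.** The subspace $S$ is *$(m,R)$-special* if it meets $B(o,\log R)$, if $\theta_S$ has size $\le R$ and entries in such a field $L'$ of degree $\le m$, and if
$$|g^{-1}\cdot\theta_S|\le R\qquad\text{for all }g\in\mathbf G(\mathbb R)^\circ\text{ with }go\in S.\tag{4.1}$$

There are at most $R^C$ such subspaces, by counting algebraic numbers of bounded degree and size. We call $S$ *special* if it is $(m,R)$-special for some $m$ and $R$.

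**Lemma 4.1.**

(a) *Let $z\in B(o,\log R)$ lie within $\varepsilon$ of two $(m,R)$-special subspaces $S,S'$. If $\varepsilon\le R^{-C}$, then $S\cap S'$ is $(m^2,R^C)$-special and $\operatorname{dist}(z,S\cap S')\le R^C\varepsilon$.*

(b) *Let $1\ne\gamma\in\mathbf G(\mathbb Q)$ have denominator $\le R$ in a fixed faithful representation. Suppose it translates a geodesic meeting $B(o,\log R)$ along itself by a length in $[0,3]$. Then this geodesic lies in a $(C,R^C)$-special subspace.*

(c) *If $2\le\dim S<n$ and $\mathrm{Stab}_\Gamma(S)\backslash S$ has finite volume, then $S$ is special.*

*Proof.* (a) Put $b=\theta_S+\theta_{S'}-2$. The orthogonal complements of the spans of $S$ and $S'$ are positive definite. Considering $(bv,v)$ therefore shows that $\ker b$ is the intersection of the two spans.

By (L1), $\ker b$ contains a vector within $R^C\varepsilon$ of $z$. This vector is timelike, which gives the distance bound. The self-adjoint matrix $b$ kills a timelike vector, so it is diagonalizable. By (L2), $\theta_{S\cap S'}$ is a polynomial in $b$ with coefficients of size $\le R^C$. This gives the size bound and (4.1).

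(b) Let $\hat\gamma\in\mathrm O(n,1)$ represent the isometry $\gamma$ of the hyperboloid. Up to sign, the products of pairs of its entries are the entries of $\rho(\gamma)$ acting on $M_N$. So $\hat\gamma$ is algebraic, of bounded degree and size $\le R^C$.

The matrix $\hat\gamma+\hat\gamma^{-1}$ is diagonalizable with real eigenvalues. Let $t$ be the largest. Then $\ker(\hat\gamma+\hat\gamma^{-1}-t)$ is the span of the axis, or of the fixed set, of $\gamma$. Call this subspace $S$. It contains the given geodesic, and it is proper because $\rho$ is injective on $\mathbf G(\mathbb Q)$.

By (L2), $\theta_S$ is a polynomial in $\hat\gamma+\hat\gamma^{-1}$ with coefficients of size $\le R^C$. If $go\in S$, then $g^{-1}\gamma g$ lies in a fixed compact subset of $\mathbf G(\mathbb R)$. So all the orthogonal matrices $\rho^\tau(g)^{-1}\hat\gamma^\tau\rho^\tau(g)$ are bounded, and (4.1) follows with $R^C$ in place of $R$.

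(c) The span of $S$ is spanned by attracting eigenvectors of loxodromic elements of $\mathrm{Stab}_\Gamma(S)$. So $\theta_S$ is algebraic. The Zariski closure $\mathbf H$ of $\mathrm{Stab}_\Gamma(S)$ in $\mathbf G$ fixes the vector $\theta_S\in M_N(L')$. By Borel density, $\mathbf H(\mathbb R)^\circ$ is transitive on $S$. Hence the left side of (4.1) is bounded. ∎

Fix an $(m,R)$-special subspace $S$ and put $\theta=\theta_S$. Let $L'$ be generated by $L$ and all conjugates of the entries of $\theta$.

Choose once and for all a $K_f$-stable $\mathcal O_L$-lattice in $M_N(L)$ that equals $M_N(\mathcal O_L)$ at the primes of $\mathcal P$. Extend it to $\mathcal O_{L'}$. For $g\in\mathbf G(\mathbb A_f)/K_f$, let $\mathfrak d(g)\in\mathbb N$ be the denominator of $g^{-1}\cdot\theta$ with respect to this lattice. Put $\mathfrak d_0=\mathfrak d(1)$, so that $\mathfrak d_0\ll R$.

**Lemma 4.2.** *For every integer $Q\ge R^C$ there is a set $\mathcal Q\subset\mathcal P$ of $Q$ primes, each at most $Q^C$, that split completely in $L'$ and do not divide $\mathfrak d_0$.*

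*Proof.* We use a classical device of Erdős. Choose an integral generator $\alpha$ of $L'$ of size $\le R^C$, and put $x=6mQ$. For integers $x^2<k\le x^2+x$, all conjugates of $\alpha+k$ have modulus in $[x^2/2,2x^2]$.

For each prime ideal $\mathfrak p$ dividing some $\alpha+k$, mark one index $k_{\mathfrak p}$ at which its valuation is largest. For $k\ne k_{\mathfrak p}$ we have $v_{\mathfrak p}(\alpha+k)\le v_{\mathfrak p}(k-k_{\mathfrak p})$. So the product of the unmarked $\alpha+k$ divides $x!$. Taking norms shows that at most $2x/3$ indices are unmarked.

We thus obtain at least $x/3$ prime ideals. They lie over at least $2Q$ rational primes, each at most $(2x^2)^m$. Discard the $O(\log R)$ primes dividing $\mathfrak d_0\operatorname{disc}(\alpha)$, and the finitely many primes removed in defining $\mathcal P$. Each remaining prime has an unramified factor of degree one, so it splits completely in the Galois field $L'$. ∎

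### 4.2. Passing to a cover

Let $\Delta=\mathrm{Stab}_\Lambda(S)$, and consider the cover
$$Z=\Delta\backslash(\mathbb H^n\times\Lambda K_f/K_f)\longrightarrow Y.$$
The functions $\operatorname{dist}(z,S)$ and $\mathfrak d(g)$ are well defined on $Z$.

For $p\in\mathcal Q$ choose an embedding $\iota:L'\to\mathbb Q_p$. Let $T$ be the neighbour operator of the factor of $\mathbf G(\mathbb Q_p)$ selected by $\rho^\iota$. Let $E$ be the indicator of the $\iota(\theta)$-stable lattices. Let $E_0\le E$ be the indicator of the condition $p\nmid\mathfrak d(g)$. These operators act on $L^2(Z)$.

**Lemma 4.3.** *If $k=\dim S\ge1$, then $\|[T,E_0]\|\ll\sqrt d$.*

*Proof.* The condition $p\nmid\mathfrak d(g)$ says that $\rho^{\iota\tau}(g_p)^{-1}\iota(\theta^\tau)\rho^{\iota\tau}(g_p)$ is integral for every $\tau$. If $\rho^\tau$ and $\rho$ have different kernels, this condition is constant along the graph of $T$.

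Outside the triality case, each remaining condition says that the lattice is stable under the orthogonal involution $\iota(h_\tau^{-1}\theta^\tau h_\tau)$. There are at most $m$ conditions. So Proposition 2.3 and the Leibniz rule give the lemma.

In the triality case $N=8$ and $d\asymp p^6$. We show that $\|TE_0\|\ll p^3$. By Proposition 2.3 it suffices to bound $ETE_0$. Choose $\tau$ such that $\alpha_\tau$ carries the standard representation to a half-spin representation.

By (4.1), the orbit of $\theta^\tau$ under the transvections along any geodesic of $S$ is bounded. These transvections act diagonalizably with positive eigenvalues, so they fix $\theta^\tau$. Thus $\mathfrak{so}_{k+1}$, acting in a half-spin representation of $\mathfrak{so}_8$, preserves a subspace of dimension $7-k$. That representation is irreducible under $\mathfrak{so}_7$, and is a sum of two irreducibles of dimension four under $\mathfrak{so}_6$. Hence $k\le4$.

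If $2\le k\le4$, both eigenspaces of $\theta$ have dimension at most five. There are then $O(p^3)$ pure lines, and $\|ETE\|\ll p^3$.

Suppose $k=1$. Then $\alpha_\tau^{-1}(\theta^\tau)$ is the value at $-1$ of a half-spin cocharacter. It is therefore represented by a skew-adjoint similitude $J$. This $J$ commutes with the transvections along $S$, and hence with $\theta$. Transport $J$ by $\iota$, and scale it to preserve the base lattice, which is possible since $p\nmid\mathfrak d_0$. Every lattice in the support of $E_0$ is $J$-stable.

Let $y$ be $\theta$-stable. We claim that it has $O(p^2)$ neighbours in the support of $E_0$.

- If $Jy\ne y$, then as in (2.4) every $J$-stable neighbour lies in $y+Jy$, which contains $y$ with index $p^2$. There are at most $p+1$ of them.
- If $Jy=y$, the neighbours in question correspond to eigenlines of $J$ in $\bar y_1$ or $\bar y_2$. These spaces have dimensions $2$ and $6$. Eigenspaces of $J$ are totally isotropic, so they have dimension at most three.

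This proves the claim. There are $O(p^4)$ pure lines, so the Schur test gives $\|ETE_0\|\ll p^3$. ∎

### 4.3. Non-concentration

Write $S_\varepsilon$ for the open $\varepsilon$-neighbourhood of $S$.

**Proposition 4.4.** *For every $m$ there are $C,\delta>0$ such that, for every $(m,R)$-special $S$ and every $0<\varepsilon<1$,*
$$\bar\mu\big(S_\varepsilon\cap B(o,\log R)\big)\le R^C\varepsilon^\delta.$$

*Proof.* We induct on $k=\dim S$, for all $m$ at once.

Suppose $S=\{z\}$. Consider the set of frames based in the closed $\varepsilon$-ball about $z$. Its translates by $a_{3i\varepsilon}$, for $0\le i\le1/(3\varepsilon)$, are disjoint. They lie over $B(z,2)$, which has $\mu$-measure at most $R^C$. The $A$-invariance of $\nu$ gives the bound $R^C\varepsilon$.

Now let $k\ge1$ and $\psi=\psi_j$. Take $Q$ and $\mathcal Q$ as in Lemma 4.2. Define subsets of $Z$ by
$$\Omega_0=\{z\in S_\varepsilon,\ \mathfrak d(g)\mid\mathfrak d_0\},\qquad\Omega_p=\{z\in S_\varepsilon,\ \mathfrak d(g)\mid p^4\mathfrak d_0,\ p\mid\mathfrak d(g)\}\quad(p\in\mathcal Q).$$
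These sets are pairwise disjoint. Let $\Omega$ be their union.

Choose $C_1\ge1$ with $\sum_{p\in\mathcal Q}p^{N-2}\le Q^{C_1}$, and put
$$r=5C_1\log Q,\qquad r'=r+2\log\max\mathcal Q.$$
Let $Z_t$ be the preimage of $Y_t$. For $\mathcal U\subset Z$ write $I(\mathcal U)=\int_{\mathcal U}|\psi|^2$.

**Multiplicity.** By (3.1), a point of $Y_{r'}$ has a representative $z\in B(o,r'+C)$. Its preimages in $\Omega$ correspond to distinct subspaces $\gamma^{-1}S$, with $\gamma\in\Lambda$, that pass within $\varepsilon$ of $z$ and have $\mathfrak d(\gamma)\le Q^C$.

Condition (4.1) is invariant under $\Lambda$. Applied at a point of $\gamma^{-1}S$ near $z$, it bounds all conjugates of $\theta_{\gamma^{-1}S}$ by $Q^C$. So these subspaces are $(m,Q^C)$-special.

It follows that the multiplicity of $\Omega$ over $Y_{r'}$ is at most $Q^C$. It is at most one outside the image of the set $\mathcal B$ of points of $B(o,r'+C)$ that lie within $\varepsilon$ of two distinct $(m,Q^C)$-special subspaces of dimension $k$. Lemma 4.1(a) and the induction hypothesis give $\delta'>0$ such that
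$$\bar\mu(\mathcal B)\le Q^C\varepsilon^{\delta'}\qquad\text{if }\varepsilon\le Q^{-C}.\tag{4.2}$$

**One prime.** Fix $p\in\mathcal Q$, and let $\lambda$ be the eigenvalue of $T$ on $\psi$. Along an edge, $\operatorname{dist}(z,S)$ and the prime-to-$p$ part of $\mathfrak d$ are constant, while $v_p(\mathfrak d)$ changes by at most two. Hence $f=\psi\,1_{\Omega_0\cup\Omega_p}$ satisfies $E_1(T-\lambda)f=0$.

Put $F=f\,1_{Z_r}$. It lies in $L^2(Z)$ by the multiplicity bound. The function $E_1(T-\lambda)F$ vanishes outside $Z_{r+\log p}$. On that set it equals $-E_1(T-\lambda)(f\,1_{Z_{r'}\setminus Z_r})$. Since $\|T-\lambda\|\le2d$, Corollary 2.4 and Lemma 4.3 give
$$I(\Omega_0\cap Z_r)\ll I(\Omega_p\cap Z_r)+p^{N-2}\,I\big(\Omega\cap(Z_{r'}\setminus Z_r)\big).$$

**All primes.** Sum over $p\in\mathcal Q$. The disjointness of the $\Omega_p$, the multiplicity bounds and Theorem B give
$$Q\,I(\Omega_0\cap Z_r)\ll1+Q^{C_1}e^{-r/5}+Q^C\int_{\mathcal B}|\psi|^2.$$
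The middle term equals one.

The map $z\mapsto(z,1)$ sends $S_\varepsilon\cap B(o,\log R)$ into $\Omega_0\cap Z_r$, with multiplicity at most $R^C$. Letting $j\to\infty$ and using (4.2), we get
$$\bar\mu\big(S_\varepsilon\cap B(o,\log R)\big)\le R^C\big(Q^{-1}+Q^C\varepsilon^{\delta'}\big).$$
Take $Q=\lfloor\varepsilon^{-\delta}\rfloor$ with $\delta$ small enough. This proves the proposition if $Q$ is at least the power of $R$ required in Lemma 4.2. Otherwise the proposition follows from the trivial bound $\bar\mu(B(o,\log R))\le R^C$. ∎

There are only countably many special subspaces. Letting $\varepsilon\to0$ and then $R\to\infty$ gives the following.

**Corollary 4.5.** *The union of all special subspaces has $\mu$-measure zero.*

## 5. Proof of Theorem A

It suffices to show that $\nu$ is Haar measure.

Fix $p\in\mathcal P$ and put $G_2=G_c\times\mathbf G(\mathbb Q_p)$. Lift $\nu$ to a $(G_c\times K_p)$-invariant probability measure $\tilde\nu$ on
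$$(\mathbf G(\mathbb Q)\cap K^p)\backslash\big(\mathbf G(\mathbb R)\times\mathbf G(\mathbb Q_p)\big).$$
Let $M_A$ be the compact part of the centralizer of $A$ in the rank-one factor. We use the following case of [EL, Theorem 1.5], which is also restated in [SS2, §1].

**Theorem (Einsiedler–Lindenstrauss).** *Suppose the $A$-invariant probability measure $\tilde\nu$ has the following three properties.*

1. *It is $G_2$-recurrent: for every Borel set $\mathcal U$ and almost every $x\in\mathcal U$, the set $\{g\in G_2:xg\in\mathcal U\}$ is unbounded.*
2. *Almost every $A$-ergodic component has positive entropy.*
3. *Almost every point has finite stabilizer in $M_A\times G_2$.*

*Then $\tilde\nu$ is an average of homogeneous measures, each invariant under $A$ and under a non-compact connected semisimple subgroup of $G_1$.*

**Recurrence.** By Lemma 2.1(b), for every $K$ there is a compact set $W\subset G_2$ such that
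$$\int_W|\phi_j(xg)|^2dg\ge K|\phi_j(x)|^2$$
for all $j$ and $x$. In the limit, $\int_W\tilde\nu(\mathcal Ug)\,dg\ge K\tilde\nu(\mathcal U)$ for every Borel set $\mathcal U$.

If recurrence fails, there is a set $\mathcal U$ of positive measure whose returns all lie in one compact set $W_0$. For this set the left side is at most $\operatorname{vol}(W_0)$, by Fubini's theorem. This is a contradiction for large $K$.

**Entropy.** Let $\mathcal C$ be a small fixed neighbourhood of the identity in $M_AA$. Let $B_\varepsilon\subset G_1$ be the open $\varepsilon$-ball about the identity. By the standard criterion ([L2, §8]; see also [SV2, proof of Theorem 6.4]), it is enough to find $c>0$ such that
$$\nu(\mathcal T)\ll\varepsilon^c,\qquad\mathcal T=g\,\mathcal C\,B_\varepsilon,\tag{5.1}$$
uniformly for $g$ in compact sets.

Let $Q=\varepsilon^{-\kappa}$ with $\kappa>0$ small. For each $q\in\mathcal P$ with $q\le Q$, choose one neighbour graph at $q$. Let $\Sigma\subset\Lambda K_f/K_f$ consist of the vertices at distance one or two from the base point in these graphs.

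Suppose first that $\mathcal T\times\Sigma\to X$ is injective. Integrate Lemma 2.1(a) over $\mathcal T$ and sum over $q$. This gives $\int_{\mathcal T}|\phi_j|^2\ll Q^{-1/2}$, and (5.1) follows.

Otherwise there is $1\ne\gamma\in\Lambda$ of denominator $\le Q^C$ with $\gamma\mathcal T\cap\mathcal T\ne\emptyset$. Let $H$ be the infinitesimal generator of $ga_tg^{-1}$. The rational matrix $\mathrm{Ad}(\gamma)-1$ has size $\le Q^C$, and it sends $H$ to a vector of length $O(\varepsilon)$. By (L1), $\gamma$ centralizes some $H'\in\mathfrak{so}(n,1)$ with $|H'-H|\le Q^C\varepsilon$.

The eigenvalues $\pm1$ of $H$ are simple. So $H'$ has simple real eigenvalues near $\pm1$, with isotropic eigenlines within $Q^C\varepsilon$ of those of $H$. The element $\gamma$ preserves both lines. It therefore translates the geodesic joining them, by a length at most $3$ since $\mathcal C$ is small.

The base points of $\mathcal T$ lie within $Q^C\varepsilon$ of this geodesic. Lemma 4.1(b) and Proposition 4.4 give $\nu(\mathcal T)\le Q^C\varepsilon^\delta$. For small $\kappa$ this again proves (5.1).

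**Stabilizers.** Suppose a point has non-trivial stabilizer in $M_A\times G_2$. Then some $1\ne\gamma\in\mathbf G(\mathbb Q)$ fixes its geodesic pointwise. By Lemma 4.1(b) and Corollary 4.5, such points form a null set.

**Conclusion.** Apply the theorem and project to $X$. Then $\nu$ is an average of probability measures, each invariant under a connected closed subgroup of $G_1$ that contains $A$ and a non-compact semisimple group.

Such a subgroup fixes no point of $\mathbb H^n\cup\partial\mathbb H^n$. By [CG], it preserves a totally geodesic subspace $S_0$ of dimension at least two, and it contains the standard copy $H_0$ of $\mathrm{Isom}(S_0)^\circ$. Since $A$ preserves $S_0$, we have $o\in S_0$ and $A\subset H_0$.

The group $H_0$ is generated by unipotent one-parameter subgroups. By Ratner's theorem [Ra], every $H_0$-ergodic probability measure is the homogeneous measure on a closed orbit $\Gamma gH_1$, with $H_1\supset H_0$ connected.

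The preceding description applies to $H_1$ as well. So either $H_1=G_1$, or $gH_1o$ is a proper totally geodesic subspace on which its stabilizer in $\Gamma$ acts with finite covolume. In the second case the subspace is special, by Lemma 4.1(c). By Corollary 4.5, components of this kind have total weight zero.

Hence $\nu$ is Haar measure. This holds for every subsequential limit, and Theorem B extends the convergence to bounded continuous test functions. ∎
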